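# The damped-driven wave kinetic equation on its full lifespan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the damped-driven wave kinetic equation from the cubic Schrödinger equation with additive noise and dissipation, up to any multiple of the kinetic time for which the kinetic solution exists. Earlier results for exact solutions of this model stop short of the kinetic time by a power of the box size $L$. No smallness of the data or of the force is assumed. The result holds on rational and irrational tori, for nonlinearity $L^{-\kappa}$ with $2/3<\kappa<1$ if $d\ge3$, and $3/4<\kappa<1$ if $d=2$.

## 1. Introduction

### 1.1 The model

Fix $d\ge2$, aspect ratios $\zeta\in[1,2]^d$, an exponent $r\in(0,1]$, and real Schwartz functions $b,c$ on $\mathbb R^d$. Write
$$k\cdot l=\sum_j\zeta_jk^jl^j,\qquad |k|^2=k\cdot k,\qquad \gamma(k)=(1+|k|^2)^r .$$
On $\mathbb R^d/L\mathbb Z^d$ expand $u=L^{-d/2}\sum_k u_ke^{2\pi i\sum k^jx^j}$, with $k\in\mathbb Z_L^d=L^{-1}\mathbb Z^d$. Let $-\Delta$ be the multiplier $|k|^2$. The Zakharov–L'vov model [ZL] is
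$$\partial_tu+i\Delta u=i\lambda\big(|u|^2-2L^{-d}\|u\|_{L^2}^2\big)u-\nu(1-\Delta)^ru+\sqrt\nu\,\dot\beta,\qquad u_k(0)=c(k)g_k. \tag{1}$$
The Fourier coefficients of $\beta$ are $b(k)\beta_k(t)$. The $g_k$ are standard complex Gaussians, the $\beta_k$ are complex Brownian motions with $\mathbb E|\beta_k(t)|^2=2t$, and all are independent. Since $\ell^1$ is a convolution algebra, (1) has a unique maximal mild solution with $(u_k)\in C([0,T_{\max});\ell^1)$.

The kinetic time is $T_{\rm kin}=\lambda^{-2}$. With $\varrho=\nu\lambda^{-2}$, the kinetic equation is
$$\partial_\tau n=\mathcal K(n)-2\varrho\gamma n+2\varrho b^2,\qquad n(0)=c^2, \tag{2}$$
$$\mathcal K(n)(k)=4\pi\iint\delta(2x\cdot y)\,(n_1n_2n_3-nn_2n_3+nn_1n_3-nn_1n_2)\,dx\,dy,$$
where $n_1=n(k+x)$, $n_2=n(k+x+y)$ and $n_3=n(k+y)$.

### 1.2 Known results

Dymov and Kuksin [DK] derived (2) for finite truncations of the Picard series.

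The best result I know for exact solutions is due to Grande and Hani [GH]. For $T_{\rm kin}=L^{2+\varepsilon-}$ and $t\le L^{-\varepsilon}T_{\rm kin}$, they approximate $\mathbb E|u_k(t)|^2$ by the first iterate of (2). For $\lambda=L^{-\kappa}$ with $\kappa<1$, their Theorem 1.2 reaches $t\le L^{-\varepsilon}T_{\rm kin}^{1/2}$. They leave open the kinetic time and longer times [GH, §1.5.1]. Dymov [D] later treated exact solutions in a different limit, where $\nu\to0$ first, again in a subcritical scaling.

Without force or dissipation, and for $d\ge3$, Deng and Hani reached a small multiple of $T_{\rm kin}$ [DH1, DH2]. They then covered the full lifespan of the kinetic solution, for all $0<\kappa<1$ [DH3].

### 1.3 The new result

**Theorem 1.** Let $\max\{\frac23,\frac3{d+2}\}<\kappa<1$, and fix $\epsilon_0\in(0,1)$ and $\tau_*,M_0\in(0,\infty)$. Let
$$\lambda=L^{-\kappa},\qquad L^{-1/\epsilon_0}\le\nu\le L^{-\epsilon_0},\qquad T=\tau_*T_{\rm kin}.$$
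Suppose that (2) has a continuous mild solution on $[0,\tau_*]$ with $|n(\tau,k)|\le M_0\langle k\rangle^{-d-1}$. Then there is $\theta=\theta(d,\kappa,\epsilon_0)>0$ such that, for every $A$ and all sufficiently large $L$, we have $\mathbb P(T_{\max}\le T)\le L^{-A}$ and
$$\sup_{0\le t\le T}\ \sup_{k\in\mathbb Z^d_L}\Big|\mathbb E\big(\mathbf 1_{T_{\max}>T}\,|u_k(t)|^2\big)-n(t/T_{\rm kin},k)\Big|\le L^{-\theta}.$$
The threshold for $L$ is uniform in $\nu$.

The theorem covers the three regimes of [GH]:

1. If $\varrho>0$ is fixed, it applies to every $\tau_*$ below the lifespan of (2) in $\langle k\rangle^{-d-1}L^\infty$.
2. If $\varrho$ is a negative power of $L$, it applies to every $\tau_*$ below the lifespan of $\partial_\tau n=\mathcal K(n)$. One may replace $n$ by that solution, with an extra error $O(\varrho)$.
3. If $\varrho$ is a positive power of $L$, it applies to every $\tau_*$. One may drop $\mathcal K$ from (2), with an extra error $O(1/\varrho)$.

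The other scaling laws, including $\kappa\ge1$, are not treated here.

### 1.4 Method and credit

Several ideas are borrowed. The diagram graphs, the role of melons ("regular couples") and ladders, the cancellation at small momentum transfer, and the use of a high-order inverse for the linearized equation come from [DH1, DH2]. Counting free momenta vertex by vertex goes back to [LS]. Summing melons by Dyson equations is classical in physics [W, ZL], as is summing a series by a conformal map.

The proof has three ingredients that I believe are new in this setting:

- We reach long times by analytic continuation in a time-dependent coupling constant. This replaces the time layers of [DH3].
- A short deletion algorithm shows that a melon-free diagram consists of ladders and a core, with a power gain proportional to the size of the core.
- A weighted $L^2$ estimate bounds ladders without logarithmic loss, also when $d=2$.

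No estimate from the papers above is used. Besides textbook facts, we use Nelson's inequality [J, Theorem 5.10 and Remark 5.11]: $\|X\|_q\le(q-1)^{D/2}\|X\|_2$ for $q\ge2$ and $X$ in the Gaussian chaoses of degree at most $D$.

## 2. Lattice estimates

Constants may depend on the fixed data of Theorem 1, but not on $L$ or $\nu$. The exponent $\theta$ may decrease from line to line. Put
$$\eta=\min\Big\{1-\kappa,\ 3\kappa-2,\ \frac{(d+2)\kappa-3}{d+4}\Big\}>0,\qquad K=\lambda L^\eta,\qquad N=\lfloor(\log L)^2\rfloor .$$
Then
$$\lambda\Big(\frac1K+\frac TL+\frac{L^2}T\Big)\lesssim L^{-\eta},\qquad(\lambda L)^3\lambda TK^d\lesssim L^{-4\eta},\qquad K^d+\frac1{TK}+\frac1L\lesssim\lambda L^{-\eta}. \tag{3}$$

We use the following conventions.

- $\int_L$ denotes $L^{-d}$ times the sum over $\mathbb Z_L^d$, or over a translate of it.
- A *box* is a cube of side $O(1)$, in any position.
- A *superposition of mass $M$* is an integral against a measure of total variation at most $M$.
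- $\|F\|_{\mathcal A}$ is the total mass of the Fourier transform of $F$, regarded as a measure.

Fix an even smooth $\chi$ with $\mathbf 1_{|x|\le1}\le\chi\le\mathbf 1_{|x|\le2}$, and set
$$E(x,y)=1-\chi(x/K)-\chi(y/K).$$
Note that $\|E\|_{\mathcal A}\lesssim1$.

Let $\Psi(X)=\prod_j\langle\operatorname{dist}(\zeta_jX^j,2\pi L\mathbb Z)\rangle^{-2}$. Poisson summation gives
$$\Big|\int_LF(k)e^{iX\cdot k}dk\Big|\lesssim\Psi(X)\max_{|\alpha|\le2d}\|\partial^\alpha F\|_{L^1}. \tag{4}$$
For $0\ne p\in\mathbb Z_L^d$, keep only the factor of $\Psi$ belonging to the largest coordinate of $p$, and integrate period by period. This gives
$$\int_0^T\Psi(2\tau p+\xi)\,d\tau\lesssim\frac1{|p|}+\frac TL\lesssim L,\qquad\int_0^T\frac\tau T\,\Psi(2\tau p)\,d\tau\lesssim\frac{L^2\log L}T+\frac TL. \tag{5}$$

Finally, define the positive functions
$$g(\tau)=\tfrac1L\#\{j\in\mathbb Z:|j|\le2L,\ \operatorname{dist}(\tau j/L,2\pi L\mathbb Z)\le1\},\qquad W(\tau)=\prod_jg(2\zeta_j\tau)+\prod_jg(4\zeta_j\tau).$$

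**Lemma 2.** Let $F(x,y)$ be supported in a box, with $\|F\|_{\mathcal A}\le1$. The following bounds are uniform in $\sigma\in\mathbb R$ and in the positions of the boxes.

(a) $\int_{S\le|\tau|\le T}W\lesssim\langle S\rangle^{-1}+L^{-\eta}$ for $S\ge0$.

(b) $\big|\iint_LF(x,y)e^{2i\tau x\cdot y}\big|\lesssim W(\tau)$.

(c) Over a box, $\iint_L\mathbf 1(|2x\cdot y-\sigma|\le1/T)\lesssim1/T$.

(d) If one of $x$, $y$, $x+y$ is fixed and the remaining variable ranges over a box, then $\int_L|E|\,\mathbf 1(|2x\cdot y-\sigma|\le1/T)\lesssim\lambda L^{-\eta}$.

(e) Let $\ell$ be one of $x$, $y$, $x+y$. If $H$ is any function with values in the unit ball of a Hilbert space, then
$$\int_{-T}^T\Big\|\iint_LF(x,y)e^{2i\tau x\cdot y}H(\ell)\Big\|^2\frac{d\tau}{W(\tau)}\lesssim1 .$$

*Proof.* (a) Put $\alpha=\tau/(2\pi L^2)$. An integer $j$ counted by $g$ satisfies $|j\alpha-a|\le1/(2\pi L)$ for some integer $a$. Two such pairs satisfy $|aj'-a'j|<1$. Hence all nonzero $j$ give the same reduced fraction $a/j=a_0/q$, with $q\le2L$, and
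$$g(\tau)\lesssim L^{-1}+q^{-1}\langle\tau-2\pi L^2a_0/q\rangle^{-1}.$$
If $|\tau|\le8T$ and $a_0\ne0$, then $|a_0|\lesssim qT/L^2$. Therefore
$$\int_{S\le|\tau|\le8T}g^2\lesssim\langle S\rangle^{-1}+TL^{-2}\log L .$$
Now use $g\lesssim1$, $d\ge2$ and Cauchy–Schwarz.

(b) Among the points $x\in L^{-1}\mathbb Z$ of an interval of length $2$, at most $Lg(\tau)$ have $\tau x$ in a given unit arc of $\mathbb R/2\pi L\mathbb Z$. This is seen by taking differences. Summing over arcs gives, over any box,
$$\int_L\Psi(2\tau x+\xi)\,dx+\int_L\Psi(4\tau x+\xi)\,dx\lesssim W(\tau). \tag{6}$$
By Fourier inversion we may assume that $F$ is a character times a product of smooth bumps in $x$ and in $y$. Apply (4) in $y$, then (6).

(c) Fix a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $[-1,1]$ and Fourier support in $[-1,1]$. Majorize the indicator by $\varphi(T(2x\cdot y-\sigma))$ and the box by a bump. Expand $\varphi$ in a Fourier integral and use (b) and (a).

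(d) Suppose $x$ is fixed. If $|x|\le K$, then $|E|=\chi(y/K)$, which contributes $O(K^d)$. Otherwise some partial derivative of $2x\cdot y$ has size $\gtrsim K$. Counting along lines in that direction gives $O(1/(TK)+1/L)$. The case of fixed $y$ is symmetric.

If $\ell=x+y$ is fixed, put $y'=y-\ell/2$, so that
$$2x\cdot y=\tfrac12|\ell|^2-2|y'|^2 .$$
The region $|y'|\le K$ contributes $O(K^d)$, and elsewhere some partial derivative has size $\gtrsim K$. Conclude by (3).

(e) If $\ell$ is $x$ or $y$, the proof of (b) bounds the norm by $CW(\tau)$, and (a) applies.

If $\ell=x+y$, fix the class of $L\ell$ modulo $2$, so that $y'$ ranges over a fixed translate of the lattice. Reduce to the case where $F$ is a character times a product of bumps in $\ell$ and in $y'$. The sum then factorizes.

Expand the squared modulus of the $y'$-sum and fix the difference of the two variables. By (4) and (6), this squared modulus is $O(W(\tau))$. The squared norm of the $\ell$-sum, integrated against $\varphi(\tau/T)$, is at most
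$$CT\iint_L\mathbf 1\big(|(\ell-\ell')\cdot(\ell+\ell')|\le2/T\big),$$
with $\ell,\ell'$ in a box. This is $O(1)$ by (c). ∎

## 3. An analytic family of couplings

### 3.1 The kinetic solution

For Lebesgue measure, Lemma 2(b) holds with $\langle\tau\rangle^{-d}$ in place of $W$, by the same proof. Integrating in $\tau$ shows that $\delta(2x\cdot y)\,dx\,dy$ gives mass $O(1)$ to every box.

Write $|F|_m=\sup\langle k\rangle^m|F|$. Decomposing into boxes shows that, for $m\ge d+1$,
$$|\mathcal K(F_1,F_2,F_3)|_m\lesssim\sum_i|F_i|_m\prod_{j\ne i}|F_j|_{d+1}.$$
This trilinear form commutes with translations, so it obeys the Leibniz rule. Moreover $|\partial^\alpha e^{-s\gamma}|\lesssim e^{-s\gamma/2}$ for $s\ge0$. Apply Gronwall's inequality, first to the weights and then to successive derivatives. It shows that every Schwartz seminorm of $n$ is bounded on $[0,\tau_*]$, uniformly in $\varrho$.

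The same estimate proves statements 2 and 3 after Theorem 1. Indeed, the comparison functions there solve the mild form of (2) up to errors $O(\varrho)$ and $O(1/\varrho)$ in $|\cdot|_{d+1}$.

### 3.2 The expansion

Put $a_k=e^{-it|k|^2}u_k$ and $R_0(t,s)=\mathbf 1_{t\ge s}e^{-\nu\gamma(t-s)}$. Kernels act by integration in time and multiplication in $k$. Equation (1) becomes
$$a=a^{(0)}+i\lambda R_0\,\mathcal N(a),$$
$$\mathcal N(a)_k=L^{-d}\sum_{x,y}(1-\mathbf 1_{x=0}-\mathbf 1_{y=0})\,e^{-2itx\cdot y}\,a_{k+x}\bar a_{k+x+y}a_{k+y}.$$
Let $\mathcal N^{\rm reg}$ be the same sum with $E(x,y)$ in place of the bracket. Then
$$\mathcal N(a)_k=\mathcal N^{\rm reg}(a)_k+2L^{-d}\sum_{p\ne0}\chi(p/K)\,V_p\,e^{it(|k-p|^2-|k|^2)}a_{k-p}, \tag{7}$$
where
$$V_p=\sum_le^{it(|l+p|^2-|l|^2)}a_{l+p}\bar a_l=\overline{V_{-p}} .$$

The modes of $a^{(0)}$ are independent circular Gaussian processes, with covariance
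$$C_0(t,s)=\int R_0(t,t')R_0(s,t')\,\mathfrak m(dt'),\qquad\mathfrak m=c^2\delta_0+2\nu b^2dt'+f\delta_{s_0}. \tag{8}$$
For equation (1), $f=0$. We allow an auxiliary function $f(k)\ge0$ and a time $s_0\in[0,T]$, in order to control the linearized equation later.

Let $\phi_{\mathbf j}(k)=\phi_0(k-\mathbf j)$, $\mathbf j\in\mathbb Z^d$, be a smooth compactly supported partition of unity. Put $\mu=3d+3$ and
$$\|F\|_{\mathcal A'}=\sum_{|\alpha|\le2d+1}\|\partial^\alpha F\|_{\mathcal A},\qquad\|F\|_m=\sup_{\mathbf j}\langle\mathbf j\rangle^m\|\phi_{\mathbf j}F\|_{\mathcal A'} .$$
Then $\|FG\|_m\lesssim\|F\|_0\|G\|_m$.

**Lemma 3.** For each $\epsilon>0$ there are $z_*\in(0,1)$, independent of $L$, and a function $h(t,z)$ on $[0,T]\times\mathbb D$ with the following properties.

- It is holomorphic in $z$ in the unit disc $\mathbb D$, and real for real $z$.
- It is a step function of $t$ with $O_\epsilon(1)$ steps.
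- $|h|\le2$, $h(t,0)=0$ and $h(t,z_*)=1$.
- For each $z$ there is $\vartheta\in[0,1]$ with $\int_0^T|h(t,z)-\mathbf 1_{t\le\vartheta T}|\,dt<\epsilon T$.

*Proof.* Let $X$ be binomial with parameters $(M,\vartheta)$, and put $H(s,\vartheta)=\mathbb P(X\ge\max(sM,1))$ for $0\le s\le1$. This is a polynomial in $\vartheta$, equal to $0$ at $\vartheta=0$ and to $1$ at $\vartheta=1$. For $\vartheta\in[0,1]$,
$$\int_0^1|H(s,\vartheta)-\mathbf 1_{s\le\vartheta}|\,ds=\mathbb E|X/M-\vartheta|\le M^{-1/2}.$$
Take $M$ large, and then take a sufficiently thin complex neighbourhood $\{\operatorname{dist}(\vartheta,[0,1])<\epsilon'\}$. Let $\Phi$ be the Riemann map from $\mathbb D$ onto it, with $\Phi(0)=0$ and $\Phi'(0)>0$. By symmetry, $\Phi$ is real on the real axis. Set $h(t,z)=H(t/T,\Phi(z))$ and $z_*=\Phi^{-1}(1)$. ∎

Treating $z$ as a real variable, let $\sum_jz^ja^{(j)}$ be the formal solution of
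$$a=a^{(0)}+i\lambda R_0\big[h(\cdot,z)\,\mathcal N(a)\big]. \tag{9}$$
Each $a^{(j)}$ has Gaussian degree at most $2j+1$. Sections 4–7 prove the following statement.

**Proposition 4.** Fix $\epsilon$ sufficiently small, independently of $L$, and let $\|f\|_\mu\le\epsilon$. For each $t\le T$ and $k\in\mathbb Z_L^d$ there is a holomorphic function $\mathcal F$ on $\mathbb D^2$ such that:

(i) $|\mathcal F|\lesssim\langle k\rangle^{-2d-2}$;

(ii) for $j,j'\le N$, its coefficient of $z_1^jz_2^{j'}$ is $\mathbb E\,a_k^{(j)}(t)\overline{a_k^{(j')}(t)}$;

(iii) if $f=0$, then $\mathcal F(z_*,z_*)=n(\lambda^2t,k)+O(L^{-\theta})$.

## 4. Summing the melons

### 4.1 Diagrams

Write $h_i(t)=h(t,z_i)$. Iterating (9) and applying Wick's theorem expresses the formal series $\sum z_1^jz_2^{j'}\mathbb E\,a^{(j)}_k\overline{a^{(j')}_k}$ as a sum over *diagrams*. A diagram consists of two ordered ternary trees with paired leaves. We regard it as a graph, as follows.

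- Both trees hang from a *root*. The root has time $t$ and two child half-edges of momentum $k$.
- Every other vertex $v$ has a time $t_v$, a sign ($+$ for $a$, $-$ for $\bar a$), one parent half-edge and three labelled child half-edges.
- Such a vertex is *regular* or *split*, according to the two terms of (7). In tree $i$ it carries $\pm i\lambda L^{-d}h_i(t_v)$, multiplied by $E$ if it is regular and by $2\chi(p/K)\mathbf 1_{p\ne0}$ if it is split.
- An *$R$-edge* joins a parent half-edge to a child half-edge and carries $R_0$. A *$C$-edge* joins two child half-edges and carries $C_0$.
- Edges are oriented by the signs, so that each non-root vertex has two incoming and two outgoing half-edges. Momentum is conserved, and $v$ carries the phase $e^{it_v\Omega_v}$, where $\Omega_v=\sum_{\rm in}|k_e|^2-\sum_{\rm out}|k_e|^2$.

If any one half-edge at $v$ carries $k'$, then the two of opposite orientation carry $k'+x$ and $k'+y$, and the last carries $k'+x+y$. In these variables $\Omega_v=\pm2x\cdot y$, and the factor of a regular vertex is $E(x,y)$.

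A *melon* is a pair of regular vertices joined by three edges. To remove it, delete the pair and join the two outer edges. Distinct melons are disjoint, and their removals commute. So every diagram reduces to a unique *reduced* diagram, which has no melons. It is recovered by replacing each edge of the reduced diagram by a *chain*. A chain is a series of melons, possibly empty, whose inner edges are themselves replaced by chains.

Every vertex has a path of parent edges to the root. Hence the two outer half-edges of a melon cannot both be child half-edges. A chain replacing an $R$-edge is therefore a sequence of parent–child melons. A chain replacing a $C$-edge consists of two such sequences, which meet at a $C$-edge or at a parent–parent melon.

Let $R^i_\pm$ be the sum of the $R$-chains of sign $\pm$ in tree $i$. Let $C^{ij}$ be the sum of the $C$-chains with $+$ end in tree $i$ and $-$ end in tree $j$. Write $G^{\mathsf T}(t,s)=G(s,t)$. The description above gives the following identities of formal series:
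$$\begin{aligned}R^i_\pm&=R_0+R_0\Sigma^i_\pm R^i_\pm,\\ C^{ij}&=(1+R^i_+\Sigma^i_+)\,C_0\,(1+R^j_-\Sigma^j_-)^{\mathsf T}+R^i_+\Sigma^{ij}(R^j_-)^{\mathsf T}.\end{aligned} \tag{10}$$
To write the melon kernels $\Sigma$, put
$$Q_\tau(F_1,F_2,F_3)(k)=\iint_LE^2e^{-2i\tau x\cdot y}F_1(k+x)F_2(k+x+y)F_3(k+y).$$
With all kernels evaluated at $(t,s)$,
$$\begin{aligned}\Sigma^{ij}&=2\lambda^2h_i(t)h_j(s)\,Q_{t-s}\big(C^{ij},(C^{ji})^{\mathsf T},C^{ij}\big),\\ \Sigma^i_+&=\lambda^2h_i(t)h_i(s)\Big[2Q_{t-s}\big(C^{ii},R^i_-,C^{ii}\big)-4Q_{t-s}\big(R^i_+,(C^{ii})^{\mathsf T},C^{ii}\big)\Big].\end{aligned}$$
The factors $2$ count pairings. The factor $4$ counts the choices of one of the two $+$ children at each vertex. The kernel $\Sigma^i_-$ is obtained from $\Sigma^i_+$ by exchanging $R_+\leftrightarrow R_-$, $C\leftrightarrow C^{\mathsf T}$ and $Q_{t-s}\leftrightarrow Q_{s-t}$.

### 4.2 Solving the Dyson system

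We measure $R_\pm$ and $\Sigma_\pm$ in $\|\cdot\|_0$. We measure $C^{ij}$ and $\Sigma^{ij}$ in $\|\cdot\|_\mu$.

**Lemma 5.** For small $\epsilon$ and large $L$, system (10) has a solution that is holomorphic on $\mathbb D^2$ and uniformly bounded for $(t,s)\in[0,T]^2$. It has the following properties.

(a) If $f=0$ and $z_1=z_2=z_*$, then $C^{12}(t,t)=n(\lambda^2t)+O(L^{-\theta})$.

(b) For $G\in\{R^i_\pm,C^{ii},(C^{ii})^{\mathsf T}\}$ and $t'\le s\le t$,
$$G(t,t')=R_0(t,s)G(s,t')+O\big((t-s)/T\big).$$

(c) For each kernel $G$ of the solution, $\phi_{\mathbf j}G$ is a superposition of kernels
$$\mathbf 1_I(t)\,\mathbf 1_{I'}(s)\,\mathbf 1_{I''}(t-s)\,F(k).$$
Here $I,I',I''$ are intervals, $F$ is supported in a box centred at $\mathbf j$, and $\|F\|_{\mathcal A'}\le1$. The mass is $O(1)$ for $R$ and $O(\langle\mathbf j\rangle^{-\mu})$ for $C$.

*Proof.* **Stability.** Localize the $F_i$ and the output to boxes, expand the $F_i$ in characters, and apply Lemma 2(b). Any three of the four boxes determine the fourth, up to $O(1)$ choices. This gives
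$$\|Q_\tau\|_\mu\lesssim W(\tau)\prod_i\|F_i\|_\mu,\qquad\|Q_\tau\|_0\lesssim W(\tau)\|F_i\|_0\prod_{j\ne i}\|F_j\|_\mu .$$
In particular, bounded kernels give $\|\Sigma(t,s)\|\lesssim W(t-s)/T$.

Consider two bounded families of kernels. Let $\Delta_R(t)$ and $\Delta_C(t)$ be the suprema over $[0,t]^2$ of their differences. By Lemma 2(a), the two right sides of (10) then differ, respectively, by at most
$$\frac CT\int_0^t(\Delta_R+\Delta_C)\qquad\text{and}\qquad C\Delta_R(t)+\frac CT\int_0^t(\Delta_R+\Delta_C).$$
So, for a large constant $\Lambda$, the right side of (10) contracts the distance
$$\sup_te^{-\Lambda t/T}\big(\sqrt\Lambda\,\Delta_R+\Delta_C\big).$$
It follows that bounded solutions are unique. It also follows that a bounded approximate solution with sufficiently small error $e$ lies within $O(e)$ of an exact solution. These constants use only $|h|\le2$, so they are independent of $\epsilon$.

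**An approximate solution.** Take first $h_i=\mathbf 1_{t\le\vartheta_iT}$ and $f=0$. Let $Q^\infty_\tau$ be $Q_\tau$ with Lebesgue measure and $E=1$. It satisfies the same bounds with $\langle\tau\rangle^{-d}$ in place of $W$. With $n=n(\lambda^2t)$, define
$$\mathcal G=2\int_{\mathbb R}Q^\infty_\tau(n,n,n)\,d\tau,\qquad\mathcal L=\int_0^\infty\big[4Q^\infty_\tau(1,n,n)-2Q^\infty_\tau(n,1,n)\big]d\tau .$$
Then $\mathcal K(n)=\mathcal G-2n\operatorname{Re}\mathcal L$. Put
$$\rho^i(t,s)=R_0(t,s)\exp\Big(-\lambda^2\int_s^th_i\mathcal L\Big),$$
$$\widetilde C^{ij}(t,s)=\int\rho^i(t,t')\overline{\rho^j(s,t')}\,\big[\mathfrak m(dt')+\lambda^2h_ih_j\mathcal G\,dt'\big].$$
All $k$-derivatives of $\rho^i$ are $O(e^{-\nu(t-s)/2})$, so $\widetilde C^{ij}$ is uniformly Schwartz. By (2),
$$\widetilde C^{ij}(t,t)=n(\lambda^2t)\qquad\text{for }t\le\min(\vartheta_i,\vartheta_j)T .$$

The family $(\rho^i,\bar\rho^i,\widetilde C^{ij})$ solves (10) exactly if $\Sigma^i_+$, $\Sigma^i_-$, $\Sigma^{ij}$ are replaced by $\delta(t-s)$ times
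$$-\lambda^2h_i\mathcal L,\qquad-\lambda^2h_i\bar{\mathcal L},\qquad\lambda^2h_ih_j\mathcal G. \tag{11}$$
Let $\widetilde\Sigma$ denote the melon kernels computed from $R_0$ and $\widetilde C$. We compare them with (11), inside the products in (10). Put $S=L^{\min(\epsilon_0,\kappa)/4}$. There are four sources of error.

- The region $|t-s|>S$ of a melon kernel contributes $O(S^{-1}+L^{-\eta})$, by Lemma 2(a).
- For $|\tau|\le S$, removing $E^2$ and comparing Riemann sums with integrals gives $Q_\tau-Q_\tau^\infty=O(K^d+S/L)$.
- The kernels $C_0$ and $\widetilde C$ are Lipschitz in time with constant $O(\nu+\lambda^2)$. So are $R_0$ and $\rho^i$ on $\{t\ge s\}$. Identifying the two times of a melon therefore costs $O((\nu+\lambda^2)S)$.
- Melon times within $S$ of an endpoint of integration, or of some $\vartheta_iT$, contribute $O(\lambda^2S)$.

The total error is $O(L^{-\theta})$. These estimates hold for each fixed number of $k$-derivatives, with the loss of a fixed power of $\langle k\rangle$. Every term of the equation for $C$ contains a Schwartz factor, which absorbs that loss.

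To avoid the loss in the equation for $R$, let $\widetilde R^i_\pm$ solve the linear equation $\widetilde R=R_0+R_0\widetilde\Sigma^i_\pm\widetilde R$. Gronwall's inequality gives
$$\|\widetilde R(t,s)-R_0(t,s)\|_0\lesssim(t-s)/T .$$
Applied on each box, it also gives $\widetilde R^i_+-\rho^i=O(L^{-\theta}\langle k\rangle^C)$, and likewise for $\widetilde R^i_--\bar\rho^i$. Using $\widetilde R$ instead of $R_0$ inside $\widetilde\Sigma_\pm$ costs
$$C\int_0^TW(\tau)\frac\tau T\,d\tau\lesssim L^{-\theta}.$$
Thus $(\widetilde R,\widetilde C)$ solves (10) up to $O(L^{-\theta})$ in our norms.

**General $z$.** Choose $\vartheta_1,\vartheta_2$ by Lemma 3. For the actual $h_i$ and $f$, the same family has error $O(\epsilon+L^{-\theta})$. Stability yields a bounded exact solution. The same $\vartheta_i$ work in a neighbourhood of $(z_1,z_2)$, where the Picard iterates are holomorphic. By uniqueness, the solution is holomorphic on $\mathbb D^2$. Taking $\vartheta_i=1$ at $z_*$ proves (a).

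**Proof of (b).** We have $R_\pm=R_0+R_0[\Sigma_\pm R_\pm]$ and
$$C^{ii}=C_0(1+R_-\Sigma_-)^{\mathsf T}+R_0\big[\Sigma_+C^{ii}+\Sigma^{ii}R_-^{\mathsf T}\big].$$
In each formula the first term satisfies (b) with no error, and the square bracket is $O(1/T)$ pointwise. This proves (b) for $R_\pm$ and $C^{ii}$. The transposed case is symmetric.

**Proof of (c).** For $R_0$ and $C_0$, use the identities
$$e^{-\nu\gamma|\tau|}=\int_0^\infty\mathbf 1_{|\tau|\le\alpha}\,\nu\gamma e^{-\nu\gamma\alpha}\,d\alpha,$$
$$C_0=\tfrac{b^2}\gamma e^{-\nu\gamma|t-s|}+\big(c^2-\tfrac{b^2}\gamma\big)R_0(t,0)R_0(s,0)+fR_0(t,s_0)R_0(s,s_0),$$
together with $\int_0^\infty\|\phi_{\mathbf j}\nu\gamma e^{-\nu\gamma\alpha}\|_{\mathcal A'}\,d\alpha\lesssim1$.

The Volterra series gives $R=R_0+R_0(\Sigma+\Sigma R\Sigma)R_0$. With (10), this shows that each kernel is $R_0$ or $C_0$ plus finitely many terms $G_1\mathcal TG_2$. Here $G_1,G_2\in\{R_0,R_0^{\mathsf T},C_0\}$ and $\iint\|\mathcal T(t',s')\|\,dt'ds'\lesssim1$. In the case of $C^{ij}$, one of the three factors carries the weight $\mu$. For fixed $t',s'$, apply the representations of $G_1$ and $G_2$. ∎

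Since $h(t,0)=0$, system (10) determines its Taylor coefficients recursively. The solution therefore has the chain sums as its Taylor series. From now on we consider only reduced diagrams, whose edges carry the kernels of Lemma 5.

## 5. The structure of a reduced diagram

Cut each split vertex into two vertices of degree two, called *marks*. The *source* holds the two child half-edges that form $V_p$. The *target* holds the parent half-edge and the remaining child. The *transfer* at a mark is its incoming momentum minus its outgoing momentum. The root counts as a source with transfer zero.

Let $\Gamma$ be a connected component after cutting, with $\mathsf n$ regular vertices and $\mathsf s$ marks. Following parent edges shows that $\Gamma$ contains a source. We only need $\mathsf n\le2N$ and $\mathsf s\le4N+1$. Choose a source $o$. We may also distinguish one regular vertex $w$. If none is distinguished, ignore the conditions on $w$ below.

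A *block* of a graph is a connected component of what remains after all bridges are removed. A *piece* is a block that contains an edge. A *leg* of a piece is an edge of $\Gamma$ with exactly one end in it. In-degrees equal out-degrees in $\Gamma$. Hence $\Gamma$ has no bridge, and each piece has as many incoming as outgoing legs.

First delete $o$. The blocks of $\Gamma-o$ lie in series, each is a piece or a mark, and their total cycle rank is $\mathsf n$. A *step* takes a piece $P$, deletes a vertex $v$ that has a leg, and replaces $P$ by the pieces of $P-v$, its *subpieces*. A leg of a subpiece is *new* if it was not a leg of $P$. The legs of the initial pieces also count as new.

The vertex $v$ is regular and has degree 2 or 3 in $P$. Since $P$ has no bridge, $P-v$ is connected or empty. Contract each block of $P-v$ to a point.

- If $v$ has degree 2, then $P$ becomes a cycle.
- If $v$ has degree 3, then $P$ becomes three paths from $v$ to one block. If that block is not a piece, it is a vertex $v^*$ of degree 3 in $P$. We call $v^*$ the *partner* of $v$.

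When $v^*$ exists, it is the only vertex joined to $v$ by three edge-disjoint paths in $P$. In all cases, each subpiece has at most three new legs.

We choose $v$ by the following rules.

- **(D)** If a regular vertex other than $w$ has degree 2 in $P$, delete one. If $w$ is the only vertex with legs, delete $w$, which then has degree 2.
- **(B)** Otherwise, if a vertex $v\ne w$ of degree 3 has no partner, delete one.
- **(R)** Otherwise, delete a vertex $v\ne w$ of degree 3. Choose an endpoint of a new leg if possible.

An (R) step is *simple* if two conditions hold. First, $w$ is neither equal nor adjacent to $v$ or $v^*$. Second, $P$ consists of $v$, $v^*$, a double edge between them, and one subpiece joined to each of them by an edge. The pair $\{v,v^*\}$ is then called a *rung*.

Let $\mathsf m$ be the number of (D) steps, and put $\mathsf q=\mathsf m+\mathsf s$.

**Lemma 6.**

(a) There are $O(\mathsf q)$ non-simple steps.

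(b) If the steps at $P$ and at its subpiece $P'$ are both simple, then the rung of $P'$ consists of the endpoints of its two new legs.

(c) If $\mathsf s=1$, $\mathsf n\ge1$ and no vertex is distinguished, then $\mathsf m\ge1$.

*Proof.* Counting cycle rank gives
$$\mathsf n=\#D+2\#B+2\#R. \tag{12}$$
Every regular vertex is deleted, or is the partner in an (R) step, or becomes isolated from a piece in which it had degree 2. By (12), exactly $\#B$ vertices are of the last kind.

Consider a regular vertex other than $w$, and the first piece in which it has degree 2. The vertex is an endpoint of a new leg of that piece, and rule (D) is applied to that piece. Hence $\#B\le3\mathsf m+1$.

Apart from the partner, an (R) step can isolate only marks and $w$. This happens at most $\mathsf s+1$ times. Every other (R) step has a subpiece, because there are no melons. Every (B) step also has a subpiece. So the forest formed by all pieces has at most $\mathsf m+\mathsf s+1$ leaves, and hence $O(\mathsf q)$ steps have two or more subpieces.

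The remaining (R) steps are simple, except for at most five that are excluded by the condition on $w$. This proves (a). In the situation of (c), every leaf of the forest is a (D) step, which proves (c).

For (b), let $v',v''$ be the endpoints in $P'$ of the new legs. They differ from $w$, so they have degree 3 in $P'$ and are distinct. One of them, say $v'$, is deleted. Let $x\ne w$ be its partner, and suppose $x\ne v''$.

The leg of $x$ is then a leg of $P$. Since (B) did not apply to $P$, the vertex $x$ has a partner in $P$. That partner must be $v'$, because three edge-disjoint paths join $x$ to $v'$. But $v'$ has degree 4 in $P$, a contradiction. ∎

By (b), a maximal run of simple steps forms a *ladder*: a sequence of rungs in which consecutive rungs are joined by two edges. There are $O(\mathsf q)$ ladders. Let their lengths be $j_1,j_2,\dots$. The regular vertices outside the ladders form the *core*. By (12), the core has $O(\mathsf q)$ vertices. For a sufficiently large constant $C$, define
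$$\omega(\Gamma)=L^{-\eta\mathsf m}(\log L)^{C\mathsf q}\prod_i\frac{C^{j_i}}{\sqrt{\lceil j_i/2\rceil!}} .$$

Contracting each ladder to a point leaves a graph of degree at most four with $O(\mathsf q)$ vertices. So at most $(C'\mathsf q)^{C'\mathsf q}\prod_i C'^{\,j_i}$ components have given $\mathsf q$ and given ladder lengths. This count includes all signs, labels and tree indices, and the choice of $w$.

The factorials make the sum over each $j_i$ converge, whatever the constants. Since $\mathsf q\lesssim(\log L)^2$, summing over $\mathsf m$ gives
$$\sum_{\Gamma\text{ with }\mathsf s\text{ marks}}\omega(\Gamma)\le(\log L)^{C\mathsf s},\qquad\sum_{\mathsf s=1,\ \mathsf n\ge1,\ \text{no }w}\omega(\Gamma)\le L^{-\eta}(\log L)^C. \tag{13}$$

## 6. The amplitude of one component

Fix the times $t_a$ and transfers $p_a$ at the marks of $\Gamma$, with $\sum p_a=0$ and $|p_a|\le1$. Let $k$ be the outgoing momentum at $o$, and write $k_e=k+l_e$ with $l_e\in\mathbb Z^d_L$.

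The factors at regular vertices do not depend on $k$. The phases at the marks depend on $k$ only through
$$\exp\Big(2ik\cdot\sum_at_ap_a\Big). \tag{14}$$
Removing this factor leaves the amplitude
$$A_\Gamma(k)=\lambda^{\mathsf n}L^{-d\mathsf n}\sum_{l}\int_{[0,T]^{\mathsf n}}\prod_eG_e(k+l_e)\prod_{v\text{ regular}}\big(\pm ih(t_v)E\big)\prod_{\text{all }v}e^{it_v\Omega_v(l)}\,dt .$$
Here $G_e$ is the kernel of $e$, evaluated at the times of its ends. This formula makes sense for every $k\in\mathbb R^d$.

**Lemma 7.** Let $|\alpha|\le2d+1$.

(a) $|\partial^\alpha A_\Gamma(k)|\le\omega(\Gamma)\langle k\rangle^{-2d-2}$.

(b) Suppose that $\mathsf s\le2$, that $|p_a|\le K$, and that a vertex $w$ is distinguished. If $t_w$ is fixed instead of being integrated, the bound holds with an extra factor $1/T$.

The same bounds hold if the kernel of an edge at $o$ is replaced by a time-independent function of norm at most one, in the norm for that type of edge.

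*Proof.* **Step 1: separating time and momentum.** Apply Lemma 5(c) to every edge. Going up the trees, the boxes of the $C$-edges determine those of the $R$-edges, up to $C^{\mathsf n+\mathsf s}$ choices. They also force
$$\langle k\rangle\le C^{\mathsf n+\mathsf s}\prod_{C\text{-edges}}\langle\mathbf j_e\rangle .$$
Summing over boxes therefore gives $C^{\mathsf n+\mathsf s}\langle k\rangle^{-(\mu-d-1)}$, and $\mu-d-1=2d+2$. Derivatives fall only on the edge kernels and produce at most $(2\mathsf n+\mathsf s)^{2d+1}$ terms. Factors $C^{\mathsf n+\mathsf s}$ are absorbed in $\omega$.

We may thus assume that each $G_e$ is a product of interval indicators in time and a function $F_e(k_e)$. The function $F_e$ is supported in a box, and $\|F_e\|_{\mathcal A}\le1$. On each $R$-edge within a ladder, we keep the condition that the parent's time is at least the child's.

**Step 2: core times.** For each integrated core time, write $h(t_v)\mathbf 1_{[0,T]}(t_v)$ as $\varphi(t_v/T)$ times a function of bounded variation. Here $\varphi$ is as in the proof of Lemma 2. The second factor is a superposition of interval indicators, of mass $O(1)$.

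There are now $O(\mathsf q)$ nonconstant indicators that involve an integrated core time. We may take their intervals inside $[-T,T]$. Average each of them over translations of size $e^{-(\log L)^4}$. The trivial bound for the amplitude is $L^{CN}$, so the resulting error is at most $e^{-(\log L)^4/2}$. This is much smaller than $\omega(\Gamma)$.

Each averaged indicator has $\mathcal A$-norm $O((\log L)^4)$. Expand them all in Fourier integrals, and integrate the core times. Each such vertex contributes $T$ times a bounded function of $\Omega_v$ supported in
$$|\Omega_v-\sigma_v|\le1/T. \tag{15}$$
The number $\sigma_v$ depends only on the Fourier parameters.

Let $J=\sum_i j_i$. In case (a), the amplitude is now a superposition, of mass $C^{\mathsf n}(\log L)^{C\mathsf q}$, of expressions
$$\lambda^{\mathsf n}T^{\mathsf n-2J}\int_{[0,T]^{2J}}\Theta(t)Z(t)\,dt. \tag{16}$$
Here $|\Theta|\le1$, and $\Theta$ vanishes unless the ladder times respect the parent order. The function $Z$ is the normalized momentum sum of the $F_e$, the factors $E$, the cutoffs (15) and the remaining phases. In case (b) there is one factor $T$ fewer.

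**Step 3: momenta.** For a piece $P$, let $Z_P$ be the same normalized sum over the momenta in $P$, with the leg momenta fixed. It depends only on those ladder times that belong to $P$. Let $\|Z_P\|$ be the supremum, over the leg momenta, of its $L^2$ norm for the measure
$$\prod_{\text{rungs in }P}\frac{dt_v\,dt_{v^*}}{T\,W(t_v-t_{v^*})}.$$
The momenta at the deleted vertex determine those on all bridges of $P-v$. We claim that
$$\|Z_P\|\le C\varkappa\prod_{\text{subpieces }P'}\|Z_{P'}\|,\qquad\varkappa=\begin{cases}\lambda L^{-\eta}&\text{for a (D) step},\\ \lambda^2&\text{for any other non-simple step},\\ 1&\text{for a simple step}.\end{cases}$$

For a non-simple step with $v\ne w$, use Minkowski's inequality, (15), and Lemma 2(d) or (c). Different subpieces involve different times, so their norms multiply.

If $w$ is deleted, it carries both legs of $P$, one incoming and one outgoing. Their momenta differ by the total transfer inside $P$, which has size at most $K$ by hypothesis. So $|E|=\chi(y/K)$, where $y$ is the free variable. Its sum is $O(K^d)$, which is $O(\lambda L^{-\eta})$.

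For a simple step, put $\tau=t_v-t_{v^*}$. The phase of the rung is $\tau\Omega_v+t_{v^*}(\Omega_v+\Omega_{v^*})$. Parametrize the momenta at $v$ by $(x,y)$, starting from its leg. The edge from $v$ to $P'$ then carries the leg momentum plus $\ell$, where $\ell$ is one of $x$, $y$, $x+y$.

The sum $\Omega_v+\Omega_{v^*}$, the momentum from $v^*$ to $P'$, and $Z_{P'}$ depend on $(x,y)$ only through $\ell$. None of them depends on $\tau$. Collect their factors in a function $H(\ell)$, with values in the $L^2$ space of $t_{v^*}$ and of the times in $P'$. The three edge functions at $v$ and the two factors $E$ form a function $F(x,y)$ supported in a box, with $\|F\|_{\mathcal A}\lesssim1$. Lemma 2(e) now proves the claim.

Multiplying over all steps and using (12), we obtain
$$\|Z\|\le C^{\mathsf n}\lambda^{\mathsf n-2J}L^{-\eta\mathsf m}.$$

**Step 4: ladder times.** In a ladder of length $j$, follow parent edges from a vertex of the middle rung. The path must leave the ladder at one end, so it visits at least $\lceil j/2\rceil$ rungs. Thus one time from each of those rungs lies in a prescribed order. Integrate the other time of every rung using $\int W\lesssim1$. This gives
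$$\int|\Theta|^2\prod_{\rm rungs}TW(t_v-t_{v^*})\,dt\le\prod_i\frac{(CT^2)^{j_i}}{\lceil j_i/2\rceil!}.$$
By Cauchy–Schwarz, (16) is at most
$$C^{\mathsf n}(\lambda^2T)^{\mathsf n-J}L^{-\eta\mathsf m}\prod_i\big(\lceil j_i/2\rceil!\big)^{-1/2}.$$
Since $\lambda^2T=\tau_*$, the lemma follows. ∎

## 7. Summing over the split vertices

### 7.1 The cancellation

A *response component* is a component that does not contain the root and has exactly one source and one target. Let the source have time $t$ and transfer $p$, and let the target have time $s$. All vertices descend from the source. So they lie in the same tree, and $\tau=t-s\ge0$.

Because $\overline{V_p}=V_{-p}$, a response component can be replaced by any other, of either sign at the target, without changing the rest of the diagram. Its total contribution is therefore
$$\Pi(t,s,p)=\int_Le^{2i\tau p\cdot k}\sum_\Gamma\pm A_\Gamma(k)\,dk .$$
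The sum runs over all response components with at most $2N$ regular vertices, and $\pm$ is the sign of the target.

**Lemma 8.** We have $|\Pi|\le(\log L)^C\Psi(2\tau p)$. If $|p|\le K$, then
$$|\Pi|\le(\log L)^C\big(|p|+\tau/T\big)\Psi(2\tau p).$$
Consequently, for $p\ne0$, the integral of $\lambda|\Pi|$ in either time is at most $(\log L)^CL^{-\eta}$.

*Proof.* The first bound follows from Lemma 7(a), (13) and (4). Now assume $|p|\le K$. Below, $O^*(X)$ denotes a function whose derivatives of order at most $2d$ are bounded by $(\log L)^CX\langle k\rangle^{-2d-2}$.

Suppose that the parent of the target is a regular vertex $w$. Then $s\le t_w\le t$. By Lemma 7(b) and (13), these components contribute $O^*(\tau/T)$ to $\sum\pm A_\Gamma$.

In the other components, an $R$-edge joins the target directly to the source. Let $D(t,s;k)$ be the sum of all reduced diagrams with at most $2N$ vertices, all regular, that hang from a $+$ end at time $t$ and a $-$ end at time $s$. All their vertices carry the coupling of the tree under consideration. These components contribute
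$$e^{i\tau|p|^2}\big[R_+(t,s;k+p)\,D(s,t;k)-R_-(t,s;k)\,D(t,s;k+p)\big]. \tag{17}$$

We claim that $D(t,s)$ and $D(s,t)$ both equal $R_0(t,s)D(s,s)+O^*(\tau/T)$. For the diagram with no vertices, this is Lemma 5(b).

In any other diagram, let $w$ be the vertex adjacent to the end at time $t$. Only times $t_w\le t$ contribute. Taking the difference replaces the kernel of that edge by
$$G(t,t_w)-R_0(t,s)G(s,t_w).$$
This is $O(\tau/T)$ for $t_w\le s$, by Lemma 5(b), and $O(1)$ for $s<t_w\le t$. Join the two ends into one mark at time $s$, apply Lemma 7(b), integrate in $t_w$, and sum by (13). This proves the claim.

Lemma 5(b) also gives $R_\pm(t,s)=R_0(t,s)+O(\tau/T)$. Hence the bracket in (17) equals
$$R_0(t,s;k)\,R_0(t,s;k+p)\,\big[D(s,s;k)-D(s,s;k+p)\big]+O^*(\tau/T).$$
The first term is $O^*(|p|)$, because Lemma 7(a) controls $2d+1$ derivatives. Now (4) gives the second bound. The last assertion follows from (5) and (3), using the first bound when $|p|>K$. ∎

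### 7.2 Proof of Proposition 4

Let $\mathcal F$ be the sum of all reduced diagrams with at most $2N$ split vertices and at most $2N$ regular vertices in each component. It is holomorphic on $\mathbb D^2$. Every omitted diagram has more than $2N$ vertices, and $h(t,0)=0$. This proves (ii).

The diagram with no vertices equals $C^{12}(t,t;k)$. By Lemma 7 and (13), the other diagrams without split vertices contribute at most $L^{-\eta}(\log L)^C\langle k\rangle^{-2d-2}$.

Consider a diagram with $\mathsf v\ge1$ split vertices and $\mathsf c$ components other than the root component. Form a connected multigraph $\mathcal H$ whose nodes are the components and whose edges are the split vertices. Its cycle rank is $\mathsf b=\mathsf v-\mathsf c$.

The transfers form a nowhere zero flow on $\mathcal H$. Thus every non-root component has at least two marks. It also has at least one source. Summing over the non-root components,
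$$\sum(\#\text{sources}-1)\le\mathsf b,\qquad\sum(\#\text{marks}-2)\le2\mathsf b .$$
Let $\mathsf c'$ be the number of these components that are not response components. Each of them contributes at least one to one of the two sums. Therefore
$$\mathsf c'\le3\mathsf b .$$

Sum over the response components first, obtaining factors $\Pi$. In every other non-root component, sum over the base momentum. By (14), (4) and Lemma 7, the result is at most
$$C\,\omega(\Gamma)\,\Psi\Big(2\sum_at_ap_a\Big).$$
The root component is bounded by $\omega(\Gamma)\langle k\rangle^{-2d-2}$. These sums use $\mathsf c$ of the $\mathsf v$ factors $L^{-d}$ carried by the split vertices.

Choose a spanning tree of $\mathcal H$, and integrate the times of its edges from the root outwards. When the edge leading to a node is reached, its time occurs only in the factor of that node. Including the factor $\lambda$ of the edge, this integral is at most:

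- $(\log L)^CL^{-\eta}$ for a response component, by Lemma 8;
- $C\lambda L\,\omega(\Gamma)$ for any other component, by (5).

The transfers of the $\mathsf b$ remaining edges determine all transfers. Each of these edges contributes $O(\lambda TK^d)$, after we integrate its time and sum its transfer.

There are at most $(\log L)^{C\mathsf v}$ ways to distribute the $2\mathsf v+1$ marks among components. The weights $\omega$ are summed by (13). Moreover, by (3) and $\mathsf c'\le3\mathsf b$,
$$(\lambda L)^{\mathsf c'}L^{-\eta(\mathsf c-\mathsf c')}(\lambda TK^d)^{\mathsf b}\le C^{\mathsf b}L^{-\eta(\mathsf c-\mathsf c')-4\eta\mathsf b}\le C^{\mathsf b}L^{-\eta\mathsf v}.$$
So the diagrams with $\mathsf v$ split vertices contribute at most $\big((\log L)^CL^{-\eta}\big)^{\mathsf v}\langle k\rangle^{-2d-2}$. Summing over $\mathsf v$ gives
$$\mathcal F=C^{12}(t,t;k)+O\big(L^{-\eta/2}\langle k\rangle^{-2d-2}\big)\qquad\text{on }\mathbb D^2 .$$
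Lemma 5 now yields (i) and (iii). ∎

## 8. Proof of Theorem 1

Take $f=0$, and let $\|\cdot\|$ denote the $\ell^1$ norm. The trilinear map underlying $\mathcal N$ has norm at most one on $\ell^1$. Proposition 4 and Cauchy's estimates give
$$\mathbb E|a^{(j)}_k(t)|^2\lesssim\langle k\rangle^{-2d-2},\qquad\mathbb E\|a^{(j)}(t)\|^2\lesssim L^{2d}\qquad(j\le N). \tag{18}$$

Fix $A$. In Steps 1–3, constants may depend on $A$. We use Markov's inequality there finitely many times, discarding events of total probability at most $L^{-A}$.

**Step 1: an approximate solution.** Fix $z_0\in(z_*,1)$ and $q>2$ with $(q-1)z_0<1$. Put
$$Y(t)=\sum_{1\le j\le N}z_0^j\|a^{(j)}(t)\| .$$
By (18) and Nelson's inequality, we may assume that $\int_0^TY^q\le L^C$. Integration by parts bounds each stochastic convolution in $a^{(0)}$ by $2\sqrt\nu\,|b(k)|$ times the supremum of a Brownian motion. So we may also assume that $\sup_t\|a^{(0)}\|\le L^C$.

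The Taylor coefficients of $h$ are bounded by $2$. Hence (9) gives $Y(0)=0$ and
$$Y(t)\le Y(s)+C\int_s^t\big(Y+\|a^{(0)}\|\big)^3 .$$
Suppose that $Y_*=\max Y$ exceeds $1+\sup\|a^{(0)}\|$. Then $Y\ge Y_*/2$ on an interval of length $\gtrsim Y_*^{-2}$, so $Y_*^{q-2}\lesssim\int Y^q$. In every case, $\sup Y\le L^C$.

Let $a^N(z)=\sum_{j\le N}z^ja^{(j)}$. Consider the power series
$$i\lambda h\,\mathcal N(a^N(z))\qquad\text{and}\qquad B(z)=i\lambda h\,D\mathcal N(a^N(z)),$$
where $D\mathcal N$ is the real derivative. Both converge absolutely at $z_0$, with bound $L^C$ uniformly in time.

Put $\varepsilon_L=(z_*/z_0)^N$, which is smaller than every power of $1/L$. Then $\hat a=a^N(z_*)$ satisfies
$$\hat a=a^{(0)}+R_0\big[i\lambda\mathcal N(\hat a)-e\big],\qquad\sup_t\|e\|\le L^C\varepsilon_L .$$
Also $B_*=B(z_*)$ has norm at most $L^{C_1}$.

**Step 2: the linearized equation.** Let $\sum z^jU_j$ be the formal solution of $U=R_0+R_0B(z)U$. For $j\le N$ and $\mathbf v\in\ell^1$, the vector $U_j(t,s)\mathbf v$ is the derivative at $\xi=0$ of $a^{(j)}(t)$ under the perturbation
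$$a^{(0)}\mapsto a^{(0)}+\xi R_0(\cdot,s)\mathbf v,\qquad\xi\in\mathbb R .$$

Take $\mathbf v=g'\mathbf e_l$, where $\mathbf e_l$ is a basis vector and $g'$ is a new independent standard complex Gaussian. The perturbed input has covariance (8), with $s_0=s$ and $f$ equal to $\xi^2$ times a bump of width less than $1/L$ centred at $l$. Thus (18) holds for it whenever $|\xi|\le(L\langle l\rangle)^{-C}$.

The perturbed $a^{(j)}$ is a polynomial in $\xi$ of degree at most $2j+1$. Bernstein's inequality $|P'(0)|\le\deg P\cdot\max_{[-1,1]}|P|$ extends by duality to polynomials with values in a Banach space. It gives
$$\mathbb E\|U_j(t,s)(g'\mathbf e_l)\|^2\le(L\langle l\rangle)^C .$$
Averaging out the imaginary or the real part of $g'$ gives the same bound for $\mathbf e_l$ and for $i\mathbf e_l$.

Let $\mathsf P$ be the projection onto $|l|\le L^{C_2}$, where $C_2$ is chosen so that $\nu L^{2rC_2}\ge4L^{C_1}$. This is possible because $\nu\ge L^{-1/\epsilon_0}$. Summing over these modes, we may assume that
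$$\sum_{j\le N}\iint\|U_j(t,s)\mathsf P\|^2_{\ell^1\to\ell^1}\,dt\,ds\le L^C .$$
The operator
$$\hat U=\sum_{j\le N}z_*^jU_j\mathsf P+R_0(1-\mathsf P)$$
therefore has norm at most $L^C$ on $L^2_t\ell^1$. It satisfies
$$\hat U=R_0B_*\hat U+R_0\big[1-\mathcal E-B_*R_0(1-\mathsf P)\big].$$
Here $\mathcal E$ collects the terms of degree greater than $N$ in $B(z)\sum_{j\le N}z^jU_j\mathsf P$, evaluated at $z_*$. Its norm is at most $L^C\varepsilon_L$. The dissipation gives
$$\|B_*R_0(1-\mathsf P)\|\le\frac{L^{C_1}}{\nu L^{2rC_2}}\le\frac14 .$$

So the square bracket is invertible, with inverse of norm at most $2$. The unique solution of $\psi=R_0(B_*\psi+F)$ therefore satisfies $\|\psi\|_{L^2_t\ell^1}\le L^C\|F\|_{L^2_t\ell^1}$. Substituting this into the equation gives
$$\sup_t\|\psi\|\le L^C\sup_t\|F\|. \tag{19}$$
By causality, (19) also holds on every initial subinterval of $[0,T]$.

**Step 3: the exact solution.** The difference $\psi=a-\hat a$ solves this linear equation with
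$$F=e+O\big(L^C\|\psi\|^2+\|\psi\|^3\big),\qquad\psi(0)=0 .$$
By (19) and a continuity argument, $\sup\|\psi\|\le L^C\varepsilon_L$ for as long as the solution exists within $[0,T]$. Hence $T_{\max}>T$ outside the discarded event.

**Step 4: expectations.** Let $N'=\lceil\log L/|\log z_*|\rceil$ and $a'=\sum_{j\le N'}z_*^ja^{(j)}$. By (18) and Proposition 4,
$$\|\hat a_k(t)-a'_k(t)\|_{L^2(\mathbb P)}\lesssim L^{-1},\qquad\mathbb E|a'_k(t)|^2=\mathcal F(z_*,z_*)+O(L^{-1}).$$
Nelson's inequality gives $\mathbb E|a_k'(t)|^4\le L^{C_3}$, with $C_3$ independent of $A$.

The nonlinearity conserves $\|a\|_{\ell^2}^2$, and the dissipation decreases it. By Itô's formula,
$$\|a(t)\|_{\ell^2}^2\le\|a(0)\|_{\ell^2}^2+2\nu t\sum_kb(k)^2+\mathcal M_t,$$
where $\mathcal M$ is a local martingale with $d\langle\mathcal M\rangle\lesssim\nu\|a\|_{\ell^2}^2dt$. Stop when $\|a\|$ is large, take first and then second moments, and apply Fatou's lemma. After enlarging $C_3$, still independently of $A$, we obtain
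$$\mathbb E\big(\mathbf 1_{T_{\max}>T}|a_k(t)|^4\big)\le L^{C_3}.$$

We may assume that $A\ge C_3+4$. Use Step 3 on the good event and Cauchy–Schwarz on its complement. This gives
$$\big\|\mathbf 1_{T_{\max}>T}\,a_k(t)-a_k'(t)\big\|_{L^2(\mathbb P)}\lesssim L^{-1}.$$
Since $|u_k|=|a_k|$, Proposition 4(iii) completes the proof. ∎
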